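\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title[Fluctuations of Gaussian Last-Passage Times]{Power-Law Fluctuations of Gaussian Last-Passage Times in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For independent copies $V_1,V_2,\ldots$ of a nonzero stationary Gaussian field on $\R^d$ with continuous sample paths, let $H_T$ be the maximum of $\sum_j(V_j(\pi_j)-|\pi_j-\pi_{j-1}|^2/2)$ over paths of length $T$ from the origin to itself. We prove that the standard deviation $\Delta_T$ of $H_T$ is at least $T^{c/(d\log 2d)}$ for large $T$, where $c>0$ is an absolute constant. This zero-temperature directed polymer therefore has no finite upper critical dimension. We also prove that $\E H_T$ lies within a constant multiple of $\Delta_T$ of its linear approximation and that, for a field of finite range, the optimal path wanders to a distance of exact order $(T\Delta_T)^{1/2}$. In particular, the path is superdiffusive in every dimension. The starting point is that the optimal path and the values of the fields along it have a jointly log-concave law. The Brunn--Minkowski inequality for this law converts any confinement of the energy along the path into a gain of entropy, and these gains accumulate over scales.
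\end{abstract}
\maketitle

\section{Introduction}

Consider a Gaussian process indexed by paths of length $T$, with variance and expected supremum both of order $T$. The general bound of Ota~\cite{Ota} on the diameter of the set of $\eps$-near-maximizers keeps this set small only when $\eps$ is small compared with one. For paths in a tree this threshold is the true one: the maximum has bounded fluctuations, and nearly disjoint paths compete at bounded energy differences~\cite{DS,Aidekon}. Whether paths in $\R^d$ behave in the same way once $d$ is large is the problem of the upper critical dimension of the Kardar--Parisi--Zhang class~\cite{KPZ}. We show that, in a Gaussian environment at zero temperature, they never do. In every dimension the relevant energy scale grows as a power of $T$.

\subsection{Main result}
Let $d\ge1$, let $V$ be a centered stationary Gaussian field on $\R^d$ with continuous sample paths and variance $\sigma^2>0$, and let $V_1,V_2,\ldots$ be independent copies of $V$. For integers $s<t$, define the energy of a path $\pi=(\pi_s,\ldots,\pi_t)$ in $\R^d$ and the last-passage time by
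\[
 X(\pi)=\sum_{j=s+1}^t\Bigl(V_j(\pi_j)-\tfrac12|\pi_j-\pi_{j-1}|^2\Bigr),
 \qquad
 h(s,x;t,y)=\max_{\pi_s=x,\ \pi_t=y}X(\pi).
\]
This is the variational formula for the Hamilton--Jacobi equation with random kicks~\cite{BK}. The maximum of $|V|$ over a unit cube has Gaussian tails~\cite{AT}, so the fields grow at most logarithmically and the maxima over paths in this paper are attained. Put
\[
 H_T=h(0,0;T,0),\qquad \Delta_T=(\Var H_T)^{1/2},\qquad v=\lim_{T\to\infty}\E H_T/T.
\]
The limit exists and equals $\sup_T\E H_T/T$ by superadditivity, and it is finite (Appendix~\ref{app:blocks}). The path $\pi^T$ attaining $H_T$ is almost surely unique (Lemma~\ref{lem:lc}).

\begin{theorem}\label{thm:main}
There are an absolute constant $c>0$ and constants $c_d,C_d>0$ depending only on $d$ such that, for all sufficiently large $T$, we have
\begin{align}
 \Delta_T&\ge T^{c/(d\log 2d)},\label{eq:power}\\
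 0\le vT-\E H_T&\le C_d\Delta_T.\label{eq:mean}
\end{align}
If, in addition, $\E V(0)V(x)=0$ for all large $|x|$, then, for all sufficiently large $T$, we have
\begin{equation}
 c_d(T\Delta_T)^{1/2}\le\E\max_{0\le t\le T}|\pi^T_t|\le C_d(T\Delta_T)^{1/2}.
 \label{eq:wander}
\end{equation}
\end{theorem}

The noise level may be arbitrarily small; the law of $V$ affects only how large $T$ must be. Write informally $\Delta_T\approx T^\chi$ and $\max_t|\pi^T_t|\approx T^\xi$. The theorem then says that $\chi>0$, that $\chi=2\xi-1$, and hence that $\xi>1/2$, in every dimension. The relation between $\chi$ and $\xi$ is obtained up to constants and without assuming that the exponents exist.

\subsection{Comparison with previous bounds}
The existence of a dimension above which $\chi=0$ has long been disputed in physics. L\"assig and Kinzelbach~\cite{LK} argued that this dimension is at most four, while simulations~\cite{MPP} find $\chi>0$ for $d=4$. The empirical formula $\chi=1/(d+2)$ of Kim and Kosterlitz~\cite{KK} suggests that \eqref{eq:power} has the right dependence on $d$ up to the logarithm.

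The classical rigorous lower bounds come from the inequality $\chi\ge(1-d\xi)/2$ of Wehr and Aizenman~\cite{WA} and from related arguments in first-passage percolation~\cite{NP,LNP}. Combined with $\chi=2\xi-1$, it gives $\chi\ge1/5$ for $d=1$ and no positive exponent for $d\ge2$. The closest work to our setting is that of Dembin, Elboim, Hadas, and Peled~\cite{DEHP}, who use the same shift invariance to prove versions of the scaling relation for minimal surfaces in random environments. For paths, their lower bounds for $\xi$ are $3/5$ when $d=1$ and $1/2$ when $d\ge2$. Superdiffusivity in higher dimensions was known for fields with slowly decaying correlations~\cite{Lacoin}. To our knowledge, no power-law lower bound was known for a short-range environment with $d\ge2$. For first-passage percolation in $\Z^{d+1}$ with $d\ge2$, even the divergence of the variance is listed as open in~\cite{ADH}. In that model, Chatterjee~\cite{Chatterjee} proved the scaling relation assuming that the exponents exist, and Alexander's method~\cite{Alexander} bounds the left-hand side of \eqref{eq:mean} by a concentration scale times a logarithm.

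The inequality of Wehr and Aizenman comes from perturbing the environment in a deterministic region, which becomes too costly as $d$ grows. We instead perturb along the optimal path. Conditioning on a sampled configuration, so that symmetry and log-concavity can be applied to the disorder, has been used for mean-field spin glasses; see, for example,~\cite{Hopfield}. Here the law is log-concave jointly in the disorder and the configuration. We also borrow the comparison of maxima at consecutive scales of Dekking and Host~\cite{DH} and a convexity theorem of Chen~\cite{Chen}. The underlying intuition is that of Brunet and Derrida~\cite{BD}: the behavior seen on a tree cannot persist when only polynomially many positions are available.

\subsection{Organization}
Section~\ref{sec:proof} proves the log-concavity, derives an entropy inequality from it (Lemma~\ref{lem:gain}), and iterates this inequality to obtain \eqref{eq:power} and \eqref{eq:mean}. Section~\ref{sec:further} returns to near-maximizers and discusses the assumptions. The coarse-graining estimates and the proof of \eqref{eq:wander} are in the appendices.

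\section{Proof of the main theorem}\label{sec:proof}

Replace each $V_j$ by $V_j-v$. This changes neither $\pi^T$ nor $\Delta_T$, and from now on we have $v=0$. Throughout, $C$ denotes an absolute constant whose value may change between occurrences. For deterministic $\lambda_j\in\R^d$, we have
\begin{equation}
 (V_j(\lambda_j+\cdot))_{j\ge1}\stackrel d=(V_j)_{j\ge1}.
 \label{eq:shift}
\end{equation}
Taking $\lambda_j$ affine in $j$ shows that $h(s,x;t,y)+|y-x|^2/(2(t-s))$ is a stationary field in $(x,y)\in\R^{2d}$, with mean $\E H_{t-s}$.

Put $\bar H_T=\max_yh(0,0;T,y)$ and, for $b>0$ and integers $L\ge1$, define
\[
 D(L)=\max_{1\le t\le L}(-\E H_t),\qquad
 \psi(b)=\sup_{T\ge1}\frac1T\log\E e^{b\bar H_T}.
\]
We have $D\ge0$ and $D(kL)\le kD(L)$ by superadditivity. Restarting a path from its best endpoint shows that $\E e^{b\bar H_T}$ is supermultiplicative, so the supremum defining $\psi$ is also a limit. The function $\psi$ is finite (Appendix~\ref{app:blocks}), and Jensen's inequality shows that it is nonnegative and nondecreasing. Taking $T=1$ shows that $\psi(b)\to\infty$ as $b\to\infty$.

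The goal is a polynomial lower bound for $\psi(b)$ as $b\downarrow0$. If $\psi$ stays small over $n$ consecutive scales, then the energy along the optimal path is confined to a range of order $dn/b$. At most of these scales, its maxima over nearby time blocks then differ by only $O(d/b)$. At such a scale, one can raise the energy in an arbitrary half of the blocks and still recognize which half was chosen. The entropy of this choice makes upper deviations cheaper, which forces $\psi$ to be larger.

\subsection{Log-concavity of the maximizer}
A probability measure $\mu$ is log-concave if $\mu(B')\ge\mu(A)^{1-\theta}\mu(B)^\theta$ whenever $0<\theta<1$ and $A,B,B'$ are Borel sets with $(1-\theta)A+\theta B\subset B'$. We use the following consequences of the theory of Pr\'ekopa and Borell~\cite{Borell}. Lebesgue measure and Gaussian measures on separable Fr\'echet spaces are log-concave. Log-concavity is preserved by products, by multiplication with a log-concave density, and, for probability measures, by continuous linear images and weak limits.

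\begin{lemma}\label{lem:lc}
For $T\ge2$, the maximizer $\pi^T$ is almost surely unique, and the law $\mu_T$ of
\[
 \bigl(\pi^T_1,\ldots,\pi^T_{T-1},\ V_1(\pi^T_1),\ldots,V_T(\pi^T_T)\bigr)
\]
is log-concave.
\end{lemma}
\begin{proof}
Identify paths from $(0,0)$ to $(T,0)$ with points of $\R^{d(T-1)}$. The quadratic form $Q(\pi)=\frac12\sum_j|\pi_j-\pi_{j-1}|^2$ is positive definite. The convex function $f\mapsto\max_\pi(X(\pi)+\ip f\pi)$ is differentiable at almost every $f$, and there the maximizer is unique. By completing the square and using \eqref{eq:shift}, the probability of uniqueness does not depend on $f$. By Fubini's theorem it equals one.

For $\beta>0$, sample $\pi$ from the density proportional to $e^{\beta X(\pi)}$, and put $W_j=V_j(\pi_j+\cdot)$. By \eqref{eq:shift}, applied for each fixed $\pi$, the pair $(\pi,W)$ has density $1/Z(\pi,W)$ with respect to the product of Lebesgue measure and the law of $(V_1,\ldots,V_T)$, where
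\[
 Z(\pi,W)=\int\exp\Bigl\{\beta\Bigl(\sum_{j<T}(W_j(u_j)-W_j(0))-Q(u)-\ip{\nabla Q(\pi)}u\Bigr)\Bigr\}\,du.
\]
For each $u$, the exponent is affine in $(\pi,W)$. By H\"older's inequality, $\log Z$ is jointly convex. Hence $(\pi,W)$ has a log-concave law, and so does its linear image $(\pi,W_1(0),\ldots,W_T(0))$. By uniqueness and Laplace's principle, the law of this image converges weakly to $\mu_T$ as $\beta\to\infty$.
\end{proof}

For a point $z=(\pi_1,\ldots,\pi_{T-1},e_1,\ldots,e_T)$, put $\pi_0=\pi_T=0$ and define its energy profile by
\[
 S_t(z)=\sum_{j\le t}\Bigl(e_j-\tfrac12|\pi_j-\pi_{j-1}|^2\Bigr),\qquad0\le t\le T.
\]
Inside probabilities and expectations, $z$ is the random vector of Lemma~\ref{lem:lc}, so that $S_T=H_T$. Each summand is concave in $z$. Therefore, for $z=(1-\theta)z'+\theta z''$, we have
\begin{equation}
 S_t(z)=(1-\theta)S_t(z')+\theta S_t(z'')+\Sigma_t,
 \qquad0=\Sigma_0\le\Sigma_1\le\cdots\le\Sigma_T.
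 \label{eq:concave}
\end{equation}
In particular, $x\mapsto\Pbb\{H_T\ge x\}$ is log-concave. By Chebyshev's inequality, it is at least $3/4$ at $\E H_T-2\Delta_T$ and at most $1/4$ at $\E H_T+2\Delta_T$. This gives $\Pbb\{H_T-\E H_T\ge(2+4u)\Delta_T\}\le3^{-u}/4$ for $u\ge0$. Integrating and using $\E H_T\le0$, we obtain
\begin{equation}
 \E e^{bH_T}\le2\qquad\text{for }0<b\le1/(8\Delta_T).
 \label{eq:exptail}
\end{equation}

\subsection{Confinement of the energy profile}\label{sec:confine}
The two lemmas of this subsection are proved in Appendices~\ref{app:blocks} and~\ref{app:profile}.

\begin{lemma}\label{lem:coarse}
For $b>0$ and integers $\ell\ge1$, we have
\begin{align}
 (T-2\ell)\psi(b)&\le\log\E e^{bH_T}+2bD(\ell)+Cd\log(T/\ell),&&T\ge3\ell,\label{eq:cg}\\
 bD(T)&\le4bD(\ell)+T\psi(b)+Cd\log(eT/\ell),&&T\ge\ell,\label{eq:deficit}\\
 \psi(b)&\le(b/a)^2\psi(a),&&a\ge b.\label{eq:quadratic}
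\end{align}
\end{lemma}

Fix an integer $L\ge1$ and a width $w>0$. Block $j$ is the time interval $[(j-1)L,jL]$, and the cell indexed by $p\in\Z^d$ is $\square(p)=w(p+[-\frac12,\frac12]^d)$. Put
\[
 Y_j(p,q)=\max_{x\in\square(p),\ y\in\square(q)}\Bigl\{h((j-1)L,x;jL,y)+\frac{|y-x|^2}{2L}\Bigr\}.
\]
These variables all have the law of $Y=Y_1(0,0)$, and different blocks use independent fields. For $T=4kL$, let $m_j$ be the maximum of the profile over block $j$, and let $\osc_j$ be its maximum minus its minimum over that block. For $F\in\R$ and $I\subset\{1,\ldots,k\}$, call the blocks $4i-2$ with $i\in I$ \emph{raised}, and define
\[
 \Omega_I=\sum_{j\text{ raised}}\bigl|S_{jL}-S_{(j-1)L}-F\bigr|+\sum_{j\text{ not raised}}\osc_j.
\]
Finally, put $\omega(L,b)=D(L)+(d+L\psi(b))/b$.

\begin{lemma}\label{lem:profile}
Let $b>0$ and $w^2=L/b$. Suppose that $\Pbb\{Y\ge F\}>0$ and that $\Pbb\{Y\ge F+s\}\le e^{-bs}\Pbb\{Y\ge F\}$ for all $s\ge0$. Then we have
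\[
 \E\bigl[\Omega_I\bigm|Y_j(0,0)\ge F\text{ for every raised }j\bigr]\le Ck\,\omega(L,b).
\]
For $I=\emptyset$, the bound holds with no assumption on $F$.
\end{lemma}

From now on $L$ and $T$ are powers of $4$. With $k=T/(4L)$, define
\[
 y_i=m_{4i-1}-m_{4i-3},\qquad
 \delta(L)=\liminf_{T\to\infty}\frac1k\sum_{i=1}^k\E|y_i|.
\]
Let $\bar m(L)$ be the average of the $m_j$ over the blocks of length $L$. The maximum of four numbers exceeds their mean by at least a quarter of the difference of any two of them. Hence we have $\bar m(4L)-\bar m(L)\ge(4k)^{-1}\sum_i|y_i|$. On the other hand, $\bar m(4^n\ell)-\bar m(\ell)$ is at most the average of $\osc_j$ over the blocks of length $4^n\ell$. Summing over scales and applying Lemma~\ref{lem:profile} with $I=\emptyset$, we obtain
\begin{equation}
 \sum_{r=0}^{n-1}\delta(4^r\ell)\le C\omega(4^n\ell,b)
 \label{eq:dh}
\end{equation}
for every power $\ell$ of $4$, every $n\ge1$, and every $b>0$.

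\subsection{An entropy inequality}
The next lemma carries a lower bound for $\psi$ from $a$ to a smaller argument. The relative step $\rho$ depends on $\delta(L)$ but not on the possibly much larger quantity $D(L)$. This is what log-concavity provides: a convex combination with a small weight reduces every cost of order $D(L)$ by that weight.

\begin{lemma}\label{lem:gain}
There is an absolute constant $J\ge1$ with the following property. Let $a>0$, $\Lambda\ge2$, and $\rho=1/(24000\Lambda)$. If $L$ is a power of $4$ with
\[
 \delta(L)\le\Lambda/a,\qquad L\psi(a)\ge J\Lambda^2\bigl(d+aD(L)\bigr),
\]
then we have $L\psi((1-\rho)a)\ge1/8$.
\end{lemma}
\begin{proof}
Put $M=1200$, $\eta=\Lambda/a$, $a_\pm=(1\pm\rho)a$, $b=a/(\Lambda\sqrt J)$, and $w^2=L/b$. The constant $J$ is taken large in the course of the proof.

\emph{Step 1 (The height of a raised block).} By \eqref{eq:boxup}, $Y$ has all positive exponential moments. Hence the upper semicontinuous function $x\mapsto e^{a_+x}\Pbb\{Y\ge x\}$ attains its maximum $\Upsilon$ at some point $F$. Since $b\le a_+$, this $F$ satisfies the assumptions of Lemma~\ref{lem:profile}. By \eqref{eq:boxlow} with $a$ in place of $b$, we have
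\[
 6^{-d}e^{L\psi(a)}\le\E e^{aY}\le1+a\int_0^\infty e^{ax}\Pbb\{Y\ge x\}\,dx\le1+\Upsilon/\rho.
\]
Since $L\psi(a)\ge J\Lambda^2d$, this gives $\Upsilon\ge e^{L\psi(a)/2}$ for large $J$. Consequently, we have
\[
 \Pbb\{Y\ge F\}\ge e^{-a_+F},\qquad F\ge L\psi(a)/(3a).
\]
Write $\omega=\omega(L,b)$. The hypothesis and \eqref{eq:quadratic} give
\[
 \omega\le\frac{aD(L)+d}b+\frac{bL\psi(a)}{a^2}\le\frac{2L\psi(a)}{a\Lambda\sqrt J}\le\frac{6F}{\Lambda\sqrt J}.
\]
Put $\theta=M\eta/F$. Then we have $\theta\le3M/J<1$ and $\theta\omega\le6M/(a\sqrt J)$.

\emph{Step 2 (Two kinds of profiles).} Let $T=4kL$ tend to infinity along a sequence realizing the limit inferior in $\delta(L)$. Put
\[
 A=\Bigl\{z:\sum_i|y_i(z)|\le4k\eta,\ \ S_T(z)\ge-\frac k{100a}\Bigr\}.
\]
We have $\E H_T=o(T)$ and, by the Gaussian Poincar\'e inequality, $\Var H_T\le\sigma^2T$. Together with Markov's inequality, this gives $\mu_T(A)\ge1/2$ for large $T$.

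For $I\subset\{1,\ldots,k\}$ with $|I|=k/2$, put
\[
 B_I=\Bigl\{z:\theta\,\Omega_I(z)\le\frac k{100a}\Bigr\}.
\]
If $J$ is large, then Lemma~\ref{lem:profile}, the bound on $\theta\omega$, and Markov's inequality show that $B_I$ has probability at least $1/2$ under the conditioning in that lemma. The conditioning event has probability $\Pbb\{Y\ge F\}^{k/2}$, so we have $\mu_T(B_I)\ge\frac12e^{-a_+Fk/2}$.

\emph{Step 3 (Convex combinations).} Let $z=(1-\theta)z'+\theta z''$ with $z'\in A$ and $z''\in B_I$, and put $x_0=kM\eta/2-k/(50a)$. Since $|S_T(z'')-kF/2|\le\Omega_I(z'')$, the identity \eqref{eq:concave} gives $S_T(z)\ge x_0+\Sigma_T$.

Let $s$ lie in block $4i-3$ and $t$ in block $4i-1$. Then $S_t(z'')-S_s(z'')$ differs from $F\1_{\{i\in I\}}$ by at most the sum of the terms of $\Omega_I(z'')$ for blocks $4i-3$, $4i-2$, and $4i-1$. Also, $\Sigma_t-\Sigma_s$ lies between $0$ and $\Sigma_{4iL}-\Sigma_{4(i-1)L}$. Both bounds are uniform in $s$ and $t$, and we have $y_i=\max_t\min_s(S_t-S_s)$. Summing over $i$, we therefore obtain
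\[
 \sum_i\bigl|y_i(z)-M\eta\1_{\{i\in I\}}\bigr|\le\sum_i|y_i(z')|+\theta\,\Omega_I(z'')+\Sigma_T\le5k\eta+\Sigma_T.
\]
Thus $(1-\theta)A+\theta B_I$ is contained in the closed set
\[
 B'_I=\Bigl\{z:S_T(z)\ge x_0,\ \ \sum_i\bigl|y_i(z)-M\eta\1_{\{i\in I\}}\bigr|\le5k\eta+S_T(z)-x_0\Bigr\}.
\]
By Lemma~\ref{lem:lc} and $\theta F=M\eta$, we have $\mu_T(B'_I)\ge\frac12e^{-a_+M\eta k/2}$.

\emph{Step 4 (Counting).} We claim that every $z$ satisfies
\begin{equation}
 \sum_I\1_{B'_I}(z)\le e^{k/10}e^{a_-(S_T(z)-x_0)}.
 \label{eq:count}
\end{equation}
If $S_T(z)<x_0$, the left-hand side is zero. If $S_T(z)>x_0+k\eta$, the right-hand side is at least $2^k$, because $a_-\eta\ge1$. In the remaining case, $z\in B'_I\cap B'_{I'}$ implies $M\eta|I\triangle I'|\le12k\eta$, that is, $|I\triangle I'|\le k/100$. The left-hand side is then at most $\sum_{j\le k/100}\binom kj\le e^{k/10}$. This proves \eqref{eq:count}.

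We integrate \eqref{eq:count} against $\mu_T$ and use $(a_+-a_-)M\eta/2=1/20$ to obtain
\[
 e^{4kL\psi(a_-)}\ge\E e^{a_-H_T}\ge\frac12\binom k{k/2}\exp\Bigl\{-\frac k{10}-\frac k{50}-\frac k{20}\Bigr\}.
\]
Letting $k\to\infty$ gives $4L\psi(a_-)\ge\log2-0.17>1/2$.
\end{proof}

\subsection{Iteration over scales}
Let $K$ be a large absolute constant, fixed in Step~1 below. Call a pair $(a,\ell)$ \emph{$n$-good} if $\ell$ is a power of $4$ and
\[
 \ell\psi(a)\ge1/8,\qquad aD(\ell)\le Kdn.
\]

\begin{proposition}\label{prop:step}
There is a positive integer $n_0\le Cd\log2d$ with the following property. If $n\ge n_0$ is an integer and $(a,\ell)$ is $n$-good, then $(a/16,\ell')$ is $(n/2)$-good for some $\ell'$ with $\ell\le\ell'\le4^n\ell$.
\end{proposition}
\begin{proof}
\emph{Step 1 (The bound on $D$).} Put $b=a/16$. Let $\ell'\in[\ell,\infty]$ be the least power of $4$ with $\ell'\ge\ell$ and $\ell'\psi(b)\ge1/8$. If $\ell'=\ell$, there is nothing to prove. Otherwise, put $L=\min\{\ell',4^n\ell\}$, so that $L\psi(b)\le1/2$. By \eqref{eq:deficit}, we have
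\begin{equation}
 bD(L)\le Kdn/4+1/2+Cd(1+n\log4)\le Kdn/2,
 \label{eq:Dbound}
\end{equation}
provided $K$ is large enough. It remains to show that $\ell'\le4^n\ell$. Suppose not, so that $L=4^n\ell$ and $L\psi(b)<1/8$.

\emph{Step 2 (Scales at which the maxima are close).} By \eqref{eq:dh} and \eqref{eq:Dbound}, we have $\sum_{r<n}\delta(4^r\ell)\le Cdn/a$. Hence there is $\Lambda$, depending only on $d$ and with $2\le\Lambda\le Cd$, such that $\delta(4^r\ell)\le\Lambda/a$ for at least $n/2$ values of $r\in\{0,\ldots,n-1\}$. Let $\rho$ be as in Lemma~\ref{lem:gain}, and put $N=\lceil3/\rho\rceil\le Cd$, so that $(1-\rho)^N\le1/16$. Let $s$ be the least integer with
\[
 4^s\ge8J\Lambda^2(d+8Kdn).
\]
We have $s\le C\log(2dn)$. We can therefore choose $n_0\le Cd\log2d$ so that $Ns+1\le n/2$ for all $n\ge n_0$. Among the above values of $r$, there are then $r_1<\cdots<r_N$ with $r_{i+1}-r_i\ge s$ for $0\le i<N$, where $r_0=0$.

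\emph{Step 3 (Accumulating the gains).} Put $\alpha_i=(1-\rho)^ia$ and $L_i=4^{r_i}\ell$. We have $L_0\psi(\alpha_0)\ge1/8$. If $L_i\psi(\alpha_i)\ge1/8$ for some $i<N$, then \eqref{eq:Dbound} gives
\[
 L_{i+1}\psi(\alpha_i)\ge J\Lambda^2(d+8Kdn)\ge J\Lambda^2\bigl(d+\alpha_iD(L_{i+1})\bigr).
\]
We also have $\delta(L_{i+1})\le\Lambda/\alpha_i$, so Lemma~\ref{lem:gain} yields $L_{i+1}\psi(\alpha_{i+1})\ge1/8$. By induction, we obtain $L\psi(b)\ge L_N\psi(\alpha_N)\ge1/8$, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{eq:power} and \eqref{eq:mean}]
For $a$ large enough, $(a,1)$ is $n$-good for some $n$. Finitely many applications of Proposition~\ref{prop:step} produce an $n_0$-good pair $(a_0,\ell_0)$. Further applications produce $n_0$-good pairs $(a_j,\ell_j)$ with
\[
 a_j=16^{-j}a_0,\qquad\ell_j\le\ell_{j+1}\le4^{n_0}\ell_j.
\]
By \eqref{eq:quadratic}, we have $\psi(a_j)\to0$, and hence $\ell_j\to\infty$.

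Let $R\ge3$ be a constant depending only on $d$. For an arbitrary large integer $T$, let $j$ be the largest index with $R\ell_j\le T$, so that $R\le T/\ell_j<4^{n_0}R$. Put $b_T=1/(8\Delta_T)$ and $b=\min\{a_j,b_T\}$. By \eqref{eq:cg} and \eqref{eq:exptail}, we have
\begin{equation}
 (T-2\ell_j)\psi(b)\le\log2+2Kdn_0+Cd\log(T/\ell_j).
 \label{eq:final}
\end{equation}
If $b=a_j$, the left-hand side is at least $(T/\ell_j-2)/8$, which is impossible when $R$ is large enough. Hence we have $b=b_T<a_j$, that is, $\Delta_T>16^j/(8a_0)$. Since $T<4^{n_0(j+1)}R\ell_0$, the last quantity is at least a positive constant times $T^{2/n_0}$. It exceeds $T^{1/n_0}$ for large $T$, which proves \eqref{eq:power}.

Moreover, we have $D(T)\le\lceil T/\ell_j\rceil D(\ell_j)\le C_d/a_j$. Combining this with $b_T<a_j$ and \eqref{eq:final}, we obtain
\begin{equation}
 D(T)\le C_d\Delta_T,\qquad T\psi(b_T)\le C_d.
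 \label{eq:natural}
\end{equation}
The first inequality gives \eqref{eq:mean}.
\end{proof}

\section{Near-maximizers and the role of the assumptions}\label{sec:further}

Let $A_\eps$ be the set of paths from $(0,0)$ to $(T,0)$ with energy at least $H_T-\eps$. The following bound is a standard use of shift invariance.

\begin{proposition}\label{prop:near}
For $\eps>0$, $0<t<T$, and a unit vector $u\in\R^d$, we have
\[
 \E\max_{\pi,\pi'\in A_\eps}\ip u{\pi_t-\pi'_t}\le(2\eps T)^{1/2}.
\]
\end{proposition}
\begin{proof}
Put $g(s)=\max_\pi(X(\pi)+s\ip u{\pi_t})$. Completing the square and using \eqref{eq:shift} gives $\E g(s)-\E g(0)=s^2t(T-t)/(2T)\le s^2T/8$. For $\pi,\pi'\in A_\eps$ and $s>0$, we have $s\ip u{\pi_t-\pi_t'}\le g(s)+g(-s)-2g(0)+2\eps$. Take expectations and choose $s^2=8\eps/T$.
\end{proof}

Theorem~\ref{thm:main} determines when this bound is informative. For a field of finite range, the spread of $A_\eps$ at any given time is negligible compared with the range of the optimal path as soon as $\eps=o(\Delta_T)$. By \eqref{eq:power}, this includes tolerances that grow as a power of $T$, in every dimension.

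\begin{remark}
The proof of Lemma~\ref{lem:lc} also applies to $G-Q$, where $Q$ is a positive definite quadratic form on $\R^n$ and $G$ is a continuous centered Gaussian process with stationary increments and subquadratic growth. Taking $W=G(\pi+\cdot)-G(\pi)$ shows that the maximizer has a log-concave law. Such maximizers are the limits of cube-root asymptotics~\cite{KP}. For Brownian motion with parabolic drift, the example treated in~\cite{Ota}, this recovers the log-concavity of Chernoff's distribution, proved by Balabdaoui and Wellner~\cite{BW}.
\end{remark}

\begin{remark}
Zero temperature is used in Lemma~\ref{lem:profile}, which needs the energy of the whole path to equal $H_T$. Some such restriction is unavoidable, since for $d\ge3$ a lattice polymer at high temperature is diffusive and its free energy has bounded fluctuations~\cite{IS,Bolthausen}. Continuous space, the quadratic cost, and the Gaussian law are all used in Lemma~\ref{lem:lc}, so the theorem does not cover lattice models. We do not prove that the exponents $\chi$ and $\xi$ exist. Finally, the lower bound in \eqref{eq:wander} needs some spatial decorrelation, since a field that is constant in space gives $\pi^T\equiv0$.
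\end{remark}

\appendix

\section{Estimates for a single block}\label{app:blocks}

We use the notation of Section~\ref{sec:confine}, with arbitrary $L\ge1$ and $w>0$. Let $Y_j^+(p)$ be the maximal energy of a path that starts in $\square(p)$ at time $(j-1)L$ and ends at any time of block $j$. Let $Y_j^-(q)$ be the maximal energy of a path that starts at any time of block $j$ and ends in $\square(q)$ at time $jL$. Paths with no steps are allowed and have energy zero. The laws of these variables do not depend on $j$, $p$, or $q$, and we write $Y^\pm$ for variables with these laws.

Put $\kappa(p)=(w^2/2L)\sum_{i=1}^d(|p_i|-1)_+^2$. A path that crosses block $j$ from $\square(p)$ to $\square(q)$ has energy at most
\begin{equation}
 Y_j(p,q)-\kappa(q-p).
 \label{eq:cross}
\end{equation}

\begin{lemma}
For $b>0$, $1\le\ell\le L$, and $x\in\R$, we have
\begin{align}
 L\psi(b)&\le\log\E e^{bY}+d\log\bigl(3+3\sqrt{L/(bw^2)}\bigr),\label{eq:boxlow}\\
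 \log\E e^{bY}&\le\log\E e^{bH_{L+2\ell}}+2bD(\ell)+dbw^2/\ell,\label{eq:boxup}\\
 \Pbb\{Y^\pm\ge x\}&\le\exp\{2L\psi(b)+2bD(L)+dbw^2/L-bx\}.\label{eq:running}
\end{align}
\end{lemma}
\begin{proof}
Summing over the cells visited at times $L,2L,\ldots,kL$ and using \eqref{eq:cross}, we obtain
\[
 \E e^{b\bar H_{kL}}\le\Bigl(\E e^{bY}\sum_{p\in\Z^d}e^{-b\kappa(p)}\Bigr)^k.
\]
Since $\sum_{i\in\Z}e^{-\alpha(|i|-1)_+^2}\le3+\sqrt{\pi/\alpha}$, letting $k\to\infty$ gives \eqref{eq:boxlow}. For $L=w=1$, the variable $Y$ is the maximum of $V_1$ over a unit cube. This case does not use the normalization $v=0$, and it shows that $v$ and $\psi$ are finite.

For \eqref{eq:boxup}, realize $Y$ on the time interval $[\ell,\ell+L]$. Choose maximizing points $x^*,y^*\in\square(0)$ measurably from the fields on this interval. We have
\[
 H_{L+2\ell}\ge h(0,0;\ell,x^*)+Y-\frac{dw^2}{2L}+h(\ell+L,y^*;L+2\ell,0).
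\]
Given those fields, the sum of the two outer terms has mean at least $-2D(\ell)-dw^2/(4\ell)$. The conditional Jensen inequality gives \eqref{eq:boxup}.

For \eqref{eq:running}, we may assume $x>0$. Let $\tau$ be the first time in $[L,2L]$ at which a path started in $\square(0)$ at time $L$ has reached energy at least $x$. On the event $\{Y_2^+(0)\ge x\}$, choose such a path measurably from $V_{L+1},\ldots,V_\tau$, and let $y$ be its endpoint. Precede it by the optimal path from $(0,0)$, and follow it by the optimal path from $(\tau,y)$ to $(2L,y)$. Given $\tau$ and $V_{L+1},\ldots,V_\tau$, the two added pieces have total mean energy at least $-2D(L)-dw^2/(8L)$. Jensen's inequality gives
\[
 e^{2L\psi(b)}\ge\E e^{b\bar H_{2L}}\ge\Pbb\{Y^+\ge x\}\,e^{b(x-2D(L)-dw^2/L)}.
\]
For $Y^-$, run the same argument backward in time, with $\hat H_{2L}=\max_xh(0,x;2L,0)$ in place of $\bar H_{2L}$. Reversing paths shows that $\hat H_{2L}$ has the law of $V_{2L}(0)+\bar H_{2L-1}$, a sum of independent terms. Since $V_1(0)\le\bar H_1$, this gives $\E e^{b\hat H_{2L}}\le e^{2L\psi(b)}$, as required.
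\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Combining \eqref{eq:boxlow} and \eqref{eq:boxup} with $L=T-2\ell$ and $w^2=\ell/b$ gives \eqref{eq:cg}.

Chen's theorem~\cite{Chen} states that, for a convex Lipschitz function $f$ of a standard Gaussian vector, the map $b\mapsto b^{-1}\log\E e^{bf}$, with value $\E f$ at $b=0$, is convex. The variable $H_t$ is an increasing limit of maxima over finitely many paths. Hence $\phi_t(b)=b^{-1}\log\E e^{bH_t}$ is convex on $[0,\infty)$, with $\phi_t(0)=\E H_t$.

For $3\ell\le t\le T$, convexity and \eqref{eq:cg} at $b/2$ give
\[
 -b\,\E H_t\le b\phi_t(b)-2b\phi_t(b/2)\le t\psi(b)+4bD(\ell)+Cd\log(t/\ell).
\]
For $t<3\ell$, we have $-\E H_t\le3D(\ell)$. This proves \eqref{eq:deficit}.

For $b\le a$, convexity and $\phi_T(0)\le0$ give $\phi_T(b)\le(b/a)T\psi(a)/a$. By \eqref{eq:cg} with $\ell=1$, we have $\psi(b)/b\le\liminf_T\phi_T(b)/T$. This proves \eqref{eq:quadratic}.
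\end{proof}

\section{Proof of the confinement estimate}\label{app:profile}

\begin{proof}[Proof of Lemma~\ref{lem:profile}]
Write $\omega=\omega(L,b)$, so that $b\omega\ge d$. Let $\Pbb_I$ and $\E_I$ denote the conditional probability and expectation in the lemma. Under $\Pbb_I$ the blocks remain independent, and the fields in the blocks that are not raised keep their original law. Put $F_j=F$ for raised blocks and $F_j=0$ otherwise, and put $U=\sum_jF_j-H_T$.

\emph{Step 1 (A competing path).} Consider a path through the origin at the times $4iL$. For $i\notin I$, use the optimal path on blocks $4i-3,\ldots,4i$; its mean energy is at least $-4D(L)$. For $i\in I$, use on block $4i-2$ a path attaining $Y_{4i-2}(0,0)$, whose energy is at least $F-d/(2b)$. Join its endpoints optimally to the origin through the other three blocks. These blocks are independent of block $4i-2$, so the two connections have total mean energy at least $-3D(L)-d/(4b)$. Summing over $i$, we obtain $\E_IU\le Ck\omega$.

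\emph{Step 2 (A bound for all paths).} Define
\[
 \zeta_j(p,q)=
 \begin{cases}
 (Y_j(p,q)-F)_+,&j\text{ raised},\\
 Y_j(p,q)_++Y_j^+(p)+Y_j^-(q),&\text{otherwise}.
 \end{cases}
\]
For a raised block, the assumption on $F$ gives
\[
 \Pbb_I\{Y_j(p,q)\ge F+s\}\le\frac{\Pbb\{Y\ge F+s\}}{\Pbb\{Y\ge F\}}\le e^{-bs},\qquad s\ge0.
\]
For the other blocks, \eqref{eq:boxup} with $\ell=L$ and \eqref{eq:running} show that each of the three terms exceeds $s\ge0$ with probability at most $e^{3b\omega-bs}$. By H\"older's inequality, we have $\E_Ie^{b\zeta_j(p,q)/6}\le e^{Cb\omega}$ in both cases. Put
\[
 \Xi=\sup_{p_0=0,\ p_1,\ldots,p_{4k}\in\Z^d}\ \sum_{j=1}^{4k}\Bigl(\zeta_j(p_{j-1},p_j)-\tfrac12\kappa(p_j-p_{j-1})\Bigr).
\]
Since $w^2=L/b$, we have $\sum_pe^{-b\kappa(p)/12}\le C^d$. Bounding the supremum by a sum and using the independence of the blocks gives $\E_Ie^{b\Xi/6}\le e^{Ckb\omega}$. Hence we have $\E_I\Xi\le Ck\omega$.

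\emph{Step 3 (The optimal path).} Let $\square(p_j)$ contain $\pi^T_{jL}$, with $p_0=0$. Write $\zeta_j=\zeta_j(p_{j-1},p_j)$, $\kappa_j=\kappa(p_j-p_{j-1})$, and $X_j=S_{jL}-S_{(j-1)L}$. By \eqref{eq:cross}, we have $X_j-F_j\le\zeta_j-\kappa_j$. Since $\sum_j(X_j-F_j)=-U$, this gives $\sum_j\kappa_j\le\sum_j\zeta_j+U$. We also have $\sum_j\zeta_j\le\Xi+\frac12\sum_j\kappa_j$. It follows that
\[
 \sum_j\zeta_j\le2\Xi+U,\qquad
 \sum_j|X_j-F_j|=2\sum_j(X_j-F_j)_++U\le2\sum_j\zeta_j+U.
\]
On a block that is not raised, the profile is at most $S_{(j-1)L}+Y_j^+(p_{j-1})$ and at least $S_{jL}-Y_j^-(p_j)$. This gives $\osc_j\le\zeta_j+|X_j|$. We conclude that $\Omega_I\le6\Xi+4U$, and Steps~1 and~2 complete the proof.
\end{proof}

\section{Proof of the scaling relation}\label{app:wander}

\begin{proof}[Proof of \eqref{eq:wander}]
Write $\Delta=\Delta_T$. By \eqref{eq:natural}, we have $\E|H_T|\le C_d\Delta$.

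\emph{Step 1 (Upper bound).} Take $L=T$, $b=b_T$, and $w^2=T/b$. By \eqref{eq:running} and \eqref{eq:natural}, we have $\E Y^\pm\le C_d\Delta$. For $q\in\R^d$, put
\[
 G_q=\max_{0\le t\le T}\max_y\Bigl\{h(0,0;t,y)+\ip qy-\tfrac12|q|^2t\Bigr\},
\]
where the term with $t=0$ is zero. By \eqref{eq:shift} with $\lambda_j=jq$, the variable $G_q$ has the law of $G_0$, and $G_0\le Y_1^+(0)$. We also have $H_T-S_t\le Y_1^-(0)$ for every $t$. This gives
\[
 \max_t\ip q{\pi^T_t}\le G_q+\tfrac12|q|^2T+Y_1^-(0)-H_T.
\]
Take expectations, and sum over the $2d$ vectors $q$ of length $(\Delta/T)^{1/2}$ along the coordinate axes.

\emph{Step 2 (The upper tail of $H_T$).} By Ehrhard's inequality~\cite{Ehrhard}, $H_T$ has the law of $f(Z)$, where $Z$ is standard normal and $f$ is convex and increasing. Put $s=f(1)-f(0)$. Convexity gives $f(0)-f(x)\le s|x|$ for $x\le0$. The log-concavity of $x\mapsto\Pbb\{H_T\ge x\}$ and $\Pbb\{Z\ge1\}<1/6$ give $\Pbb\{H_T\ge f(0)+us\}\le3^{-u}/2$ for $u\ge1$. Hence we have $\Delta\le Cs$. The median $f(0)$ is at least $\E H_T-\Delta\ge-C_d\Delta$, and $f(x)\ge f(0)+sx$ for $x\ge1$. Therefore, for each $\lambda>0$, there is $p=p(\lambda,d)>0$ such that $\Pbb\{H_T\ge\lambda\Delta\}\ge2p$ for large $T$.

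\emph{Step 3 (Independent tubes).} Let $r>0$ be such that $\E V(0)V(x)=0$ for $|x|\ge r$, and put $R=p^{-1}\E\max_t|\pi_t^T|$. By Step~2 and Markov's inequality, with probability at least $p$ there is a path from $(0,0)$ to $(T,0)$ that has energy at least $\lambda\Delta$ and stays in the closed ball of radius $R$. Put $N=\lceil1/p\rceil$, and let $x_0=0,x_1,\ldots,x_{N-1}$ be points on a line with spacing $2R+r$. The translates of this event by the space-time vectors $(T,x_i)$ are independent. Hence
\[
 H^*=\max_{i<N}h(T,x_i;2T,x_i)
\]
is at least $\lambda\Delta$ with probability at least $1/2$. On the complementary event we use $H^*\ge h(T,0;2T,0)$, and we obtain $\E H^*\ge(\lambda/2-C_d)\Delta$.

Joining the best of these $N$ paths to $(0,0)$ and $(3T,0)$ gives
\[
 0\ge\E H_{3T}\ge\E H^*-2D(T)-N^2(2R+r)^2/T.
\]
By \eqref{eq:natural}, we can choose $\lambda$ depending only on $d$ so that this yields $N^2(2R+r)^2\ge T\Delta$. Since $T\Delta\to\infty$, we obtain $R\ge(T\Delta)^{1/2}/(4N)$ for large $T$. This proves the lower bound.
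\end{proof}

\end{document}
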